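\documentclass[12pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{pro}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem*{dmlcon}{Dynamical Mordell-Lang Conjecture}
\numberwithin{equation}{section}

\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\sW}{\mathcal W}
\newcommand{\sO}{\mathcal O}
\newcommand{\fU}{\mathfrak U}
\newcommand{\fm}{\mathfrak m}
\newcommand{\sN}{\mathsf N}
\newcommand{\PP}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Cr}{\mathrm{Cr}}
\newcommand{\pair}[2]{\langle #1,#2\rangle}

\begin{document}
\title[]{Dynamical Mordell-Lang conjecture in dimension two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the dynamical Mordell-Lang conjecture for all endomorphisms of quasiprojective surfaces in characteristic zero. We also prove it for rational surface maps whose dynamical degrees satisfy $\la_1>1$ and $\la_2\leq\la_1$. Over $\overline{\mathbb Q}$, we show that the $abc$ conjecture removes the second condition.
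\end{abstract}
\maketitle

\section{Introduction}
By theorems of Faltings \cite{Fal} and Vojta \cite{Voj96}, a subvariety of a complex semiabelian variety meets a finitely generated subgroup in finitely many cosets. Ghioca and Tucker predicted the same behaviour when the subgroup is replaced by an orbit.

\begin{dmlcon}[\cite{GT}]
Let $f$ be an endomorphism of a complex quasiprojective variety $U$. For every subvariety $V$ and every point $x$ of $U$, the set $\{n\geq0\mid f^n(x)\in V\}$ is a finite union of arithmetic progressions.
\end{dmlcon}
A single integer counts as an arithmetic progression.

Bell, Ghioca and Tucker \cite{BGT} settled the case of \'etale maps. Xie proved the conjecture for birational polynomial morphisms of $\mathbb A^2$ \cite{Xie14}, and then for all polynomial endomorphisms of $\mathbb A^2$ \cite{Xie17,Xie23}. Other known cases include certain skew-linear maps \cite{GX}, split maps of the product of an affine curve and a projective curve over $\overline{\mathbb Q}$ \cite{XYZ}, and curves under many regular endomorphisms of $\mathbb A^N$ \cite{YZ}. See also \cite{Gm} for $\mathbb G_m\times\mathbb A^1$.
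\medskip

We prove the whole conjecture in dimension two.

\begin{thmA}
Let $U$ be a quasiprojective variety of dimension at most two over an algebraically closed field $k$ of characteristic $0$, and let $f:U\to U$ be any morphism. For every subvariety $V$ and every $x\in U(k)$, the set $\{n\geq0\mid f^n(x)\in V\}$ is a finite union of arithmetic progressions.
\end{thmA}

The question also makes sense for a dominant rational self-map $f$ of a surface. Write $\la_1$ for its first dynamical degree and $\la_2\leq\la_1^2$ for its topological degree.

\begin{thmB}
Let $f$ be a dominant rational self-map of a surface over $k$, with $\la_1>1$. Assume that either
\begin{enumerate}
\item[(i)] $\la_2\leq\la_1$, or
\item[(ii)] $k=\overline{\mathbb Q}$ and the $abc$ conjecture holds over number fields.
\end{enumerate}
Then the conclusion of Theorem A holds for every $x$ whose orbit avoids the indeterminacy set $I(f)$.
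\end{thmB}

Theorems A and B(i) are unconditional. A proof of the $abc$ conjecture has recently been announced by OpenAI (see its use in \cite{H10}). We have not checked it, so we keep the hypothesis explicit in (ii).

We do not settle rational maps with $\la_1=1$, nor dimension three. Indeed, the maps $(t,u,v)\mapsto(t+1,c(t)v,a(t)v+b(t)u)$ of $\mathbb A^3$, and their projectivizations on $\PP^1\times\PP^1$, encode the zeros of second order recurrences with polynomial coefficients. To our knowledge the Skolem--Mahler--Lech problem for these is open; see \cite{BBY}.
\medskip

Here is the plan of the proof. Suppose that a dense orbit $x_n=f^n(x)$ meets a curve $C$ infinitely often. As in \cite{Xie17}, this produces a chain $\cdots\to C_{-1}\to C_0=C\to C_1\to\cdots$ of curves of genus at most one. We study the limits of their classes in the space introduced in \cite{BFJ}; limits of the valuations attached to such a chain are used in \cite{YZ}. The first outcome is that heights grow at the maximal rate.

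\begin{thm}\label{growth}
Let $f$ be a dominant rational self-map of a smooth projective surface over a finitely generated field of characteristic $0$, with $\la_1>1$. Let $(x_n)$ be a dense orbit which meets some curve infinitely often, and let $h\geq1$ be an ample height. For every $1<\rho<\la_1$ there is $c>0$ such that $h(x_{n+j})\geq c\rho^jh(x_n)$ for all $n,j\geq0$.
\end{thm}

The comparison of heights along a curve follows \cite{XY}, and the proof uses a recursive inequality in the style of \cite{XieRec}. Theorem B(i) is a consequence.

Now let $\la_2>\la_1$. Two points of the orbit on $C$ are congruent modulo a very large ideal, and the orbit is periodic modulo that ideal. This forces the degrees of the curves $C_m$, $m<0$, to grow exponentially along a subsequence. We show that wandering critical curves are almost always incompatible with such growth. The tool is the following inequality, whose proof adapts Bogomolov's method \cite{Bog}.

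\begin{thm}\label{forms}
Let $\Gamma_\ell$ be irreducible curves of bounded geometric genus and of degrees $t_\ell\to\infty$ on a smooth projective surface $Y$ over $k$. Let $\alpha_1,\dots,\alpha_4$ be rational $1$-forms with poles bounded by an effective divisor $M$, with $\alpha_1\wedge\alpha_2\neq0$. Assume that the limits
$$\mu=\lim\frac{M\cdot\Gamma_\ell}{t_\ell},\qquad H_r=\lim\frac1{t_\ell}\deg\big((\alpha_i\wedge\alpha_j)_{i<j\leq r}:\Gamma_\ell\dashrightarrow\PP^{\binom r2-1}\big)$$
exist for $r=3,4$, the degree being that of the pull-back of $\sO(1)$. If $H_4\geq3H_3$, then $H_3\leq6\mu$.
\end{thm}

In the cases that remain we find a prime modulo which the orbit avoids the critical locus, and we conclude by the $p$-adic method of \cite{BGT}.
\medskip

Section \ref{basics} collects background material. Section \ref{genus} proves Theorem \ref{forms}. Section \ref{dml} sets up the chain of curves and the $p$-adic argument, and Section \ref{positivity} gives a criterion for an eigenclass to meet $C$. Section \ref{zero} treats endomorphisms with $\la_1=1$. Section \ref{heights} proves Theorems \ref{growth} and B(i). Section \ref{degrees} studies the degrees of the $C_m$, and Section \ref{final} completes the proofs.

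\section{Notations and basics}\label{basics}
Our statements involve finitely many coefficients. So we take $k=\overline K$, where $K$ is finitely generated over $\mathbb Q$ and all data are defined over $K$. The letter $c$ denotes positive constants that may change from line to line.

\subsection{Classes on surfaces}
We refer to \cite{BFJ}. Let $X$ be a smooth projective surface and $L$ a very ample divisor. A \emph{model} is a smooth projective surface $Y$ with a birational morphism to $X$. A \emph{prime divisor over $X$} is an irreducible curve $E$ in a model, identified with its strict transforms $E_Y$.

A \emph{class} $\om$ is a family $\om_Y\in N^1(Y)_{\mathbb R}$ compatible with push-forward. It is \emph{Cartier} if it is pulled back from one model, \emph{nef} if every $\om_Y$ is nef, and \emph{normalized} if $L\cdot\om=1$. Convergence means convergence on each model. Each point $p$, possibly infinitely near, has an exceptional class $\mathbf e_p$. For nef $\om$ we have
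$$\om=\om_X-\sum_pm_p(\om)\mathbf e_p,\qquad m_p(\om)\geq0,\qquad \om^2=\inf_Y\om_Y^2\geq0 .$$
Thus nef classes lie in the space $\mathrm L^2$ of classes with square summable multiplicities, where the Hodge index theorem holds. In particular, two normalized nef classes are orthogonal only if they are equal. For nef classes,
\begin{equation}\label{rkt}
\alpha^2\,(\beta\cdot\gamma)\leq2(\alpha\cdot\beta)(\alpha\cdot\gamma).
\end{equation}
An irreducible curve $\Gamma\subset X$ defines the class $(\Gamma_Y)_Y$, whose multiplicities are at most $L\cdot\Gamma$. Any sequence of distinct curves, once normalized, has a subsequence converging to a nef class.

A dominant rational map induces adjoint continuous operators $f^*$ and $f_*$, which preserve nef classes and Cartier classes. For a self-map, $f_*f^*=\la_2$. Put $L_n=f^{n*}L$ and $\deg f^n=L_n\cdot L$, so that $\la_1=\lim(\deg f^n)^{1/n}$.

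\begin{thm}[{\cite[\S3]{BFJ}}]\label{bfj}
There are normalized nef classes $\theta,\theta_*$ with $f^*\theta=\la_1\theta$ and $f_*\theta_*=\la_1\theta_*$. If $\la_2<\la_1^2$, then $\theta\cdot\theta_*>0$, and for each $\alpha\in\mathrm L^2$,
$$f^{n*}\alpha=\la_1^n\frac{\alpha\cdot\theta_*}{\theta\cdot\theta_*}\,\theta+O(\la_2^{n/2})\quad\text{in }\mathrm L^2 .$$
\end{thm}

For a nef class $\om$ and a prime divisor $E$ over $X$, set
$$\pair\om E=\inf_Y\om\cdot E_Y\geq0,\qquad\kappa(\om)=\sup_YK_Y\cdot\om=K_X\cdot\om+\sum_pm_p(\om).$$
The infimum is over the models containing $E$. A dominant rational map of surfaces $\phi$ sends a prime divisor $F$ to a prime divisor $\phi(F)$, with some ramification index $e_F(\phi)$.

\begin{lem}\label{proj}
For nef classes the following hold.
\begin{enumerate}
\item[(a)] $\pair{\phi^*\om}F=\deg(F\to\phi(F))\,\pair\om{\phi(F)}$.
\item[(b)] $\pair{\phi_*\om}E=\sum_{\phi(F)=E}e_F(\phi)\pair\om F$.
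\item[(c)] If $\kappa(\om)<\infty$ and $\Gamma_\ell/(L\cdot\Gamma_\ell)\to\om'$, then $\pair\om{\Gamma_\ell}/(L\cdot\Gamma_\ell)\to\om\cdot\om'$.
\end{enumerate}
\end{lem}
\begin{proof}
In (a) and (b), the inequalities $\geq$ follow by adjunction. Indeed the Cartier classes $\phi_*F_{Y'}$ and $\phi^*E_Y$ are effective and contain the indicated components.

For the converses, recall that on any higher model $\om_Y-\om$ is an effective divisor, exceptional over $Y$. In (a), take $Y$ containing $\phi(F)$ and $Y'$ on which $\phi$ is a morphism to $Y$. Then $\phi^*(\om_Y-\om)$ is effective on $Y'$ and does not contain $F$, so $\phi^*\om\cdot F_{Y'}\leq\phi^*\om_Y\cdot F_{Y'}$. In (b), take $Y'$ containing all the $F$, and $Y$ such that $Y'\dashrightarrow Y$ contracts no curve. Then $\phi_*(\om_{Y'}-\om)$ is effective on $Y$ and does not contain $E$, so $\phi_*\om\cdot E_Y\leq\om_{Y'}\cdot\phi^*E_Y=\sum e_F(\phi)\,\om\cdot F_{Y'}$.

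Part (c) is dominated convergence, since $\sum m_p(\om)<\infty$.
\end{proof}

We also use two classical results. \emph{Siu's criterion} \cite[Theorem 2.2.15]{Laz} says that if $F,G$ are nef on a projective variety of dimension $d$ and $F^d>dF^{d-1}\cdot G$, then $F-G$ is big. By \cite[Theorem 2.1]{Tot}, three or more pairwise disjoint, numerically proportional irreducible curves on a smooth projective surface are supports of fibres of one fibration.

\subsection{Heights}
Let $R$ be a finitely generated ring with fraction field $K$, smooth over $\Z$. We enlarge it freely, so that any given finite set of varieties, morphisms and inclusions extends over $R$. The theorems of Faltings and Siegel hold in this setting \cite{Lang}: a curve with infinitely many $K$-points has genus at most one, and a curve with infinitely many $R$-points has at most two places at infinity.

We use Moriwaki's heights \cite{Mor,Voj21}, which are the usual ones when $K$ is a number field. They obey Weil's height machine and have the Northcott property over $K$. They come from a product formula in which each prime divisor $v$ of $\operatorname{Spec}R$ has a weight $w_v\geq0$. The other places are archimedean or finite in number. For distinct $P,Q\in\PP^N(K)$, let $i_v(P,Q)$ be the largest $i$ with $P\equiv Q\bmod v^i$. If a form $F$ over $K$ vanishes at $Q$ but not at $P$, the product formula gives
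\begin{equation}\label{liouville}
\sum_vw_v\,i_v(P,Q)\leq h(F)+(h(P)+c)\deg F.
\end{equation}

\begin{lem}\label{roth}
Let $S$ be an infinite set of $K$-points of an irreducible curve in $\PP^N$. There are $P\in S$ and $c>0$ such that $\sum_vw_v\,i_v(P,Q)\geq c\,h(Q)$ for infinitely many $Q\in S$.
\end{lem}
\begin{proof}
Take a function $t$ of degree $e\geq1$ on the normalization, and $P_1,\dots,P_{4e}\in S$ with distinct finite values of $t$. By Roth's theorem over $K$ \cite{Voj21}, the proximity functions of $t(Q)$ to the $t(P_i)$ add up to at most $3h(t(Q))+O(1)$. So the same bound holds for the proximity of $Q$ to $\sum P_i$. The height of $Q$ relative to $\sum P_i$ is $(4+o(1))h(t(Q))$. Hence the counting function of $\sum P_i$ is at least $(1+o(1))h(t(Q))$, and one of the $P_i$ works.
\end{proof}

\section{Curves of bounded genus}\label{genus}
Let $\Gamma_\ell\subset Y$ be irreducible curves whose degrees tend to infinity, and let $\Gamma_\ell'\subset\PP(\Omega_Y)$ be their tangent lifts. Then \emph{a proper closed subset of $\PP(\Omega_Y)$ contains only finitely many $\Gamma'_\ell$.} Indeed, a surface in $\PP(\Omega_Y)$ dominating $Y$ carries a foliation that leaves invariant the lifts it contains. By Jouanolou's theorem \cite{Jou}, this foliation has finitely many invariant curves or a rational first integral, and in both cases their degrees are bounded.

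Consequently, a big class on a projective birational model of $\PP(\Omega_Y)$ has nonnegative degree on $\Gamma'_\ell$ for large $\ell$.

\begin{proof}[Proof of Theorem \ref{forms}]
We may assume $H_3>0$. Blow up $Y$ so that the two maps in the statement are morphisms. For $r=3,4$ the forms $\alpha_1,\dots,\alpha_r$ then define a rank two quotient bundle $G_r$ of $\sO^r$, with nef determinant $D_r$. After extraction, $\Gamma_\ell/t_\ell$ tends to a nef class $\om\in N^1(Y)_{\mathbb R}$, and $H_r=D_r\cdot\om$.

The kernel $N$ of $\sO^4\to G_4$ contains the kernel $\sO(-D_3)$ of $\sO^3\to G_3$ as a subbundle. So the tautological class $\xi$ of $\PP(G_4)$, which is nef, satisfies
$$\xi^3=c_1(G_4)^2-c_2(G_4)=c_2(N)=D_3\cdot(D_4-D_3).$$
For $A>0$ put $F=\xi+A\om$. Then
$$F^3-F^2\cdot D_3=-D_3^2+3AH_4+3A^2\om^2-2AH_3\geq7AH_3-D_3^2.$$
If $\om^2>0$, take $A=H_3/(6\om^2)$. The right side is then positive, because $D_3^2\leq H_3^2/\om^2$. If $\om^2=0$, take $A$ large. In both cases Siu's criterion shows that $\xi+A\om-D_3/3$ is big.

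Now $\PP(G_4)$ is birational to $\PP(\Omega_Y)$. On $\Gamma'_\ell$, the map defined by $\xi$ is given by the restrictions of the four forms, so $\xi\cdot\Gamma'_\ell\leq M\cdot\Gamma_\ell+O(1)$. In the limit, $\mu\geq H_3/3-A\om^2\geq H_3/6$.
\end{proof}

\begin{lem}\label{isotropic}
Let $\om$ be a normalized limit of distinct irreducible curves $\Gamma_\ell\subset X$ of genus at most one. If $\om^2=0$, then $\kappa(\om)\leq0$.
\end{lem}
\begin{proof}
Suppose first that infinitely many $\Gamma_\ell$ have the same degree $\delta$. Then $\delta\om$ has integral multiplicities, so it is Cartier. On any high model $Y$, almost all these curves have class $\delta\om$ and are pairwise disjoint. They are therefore fibres of a fibration, almost all smooth, and $K_Y\cdot\om\leq0$ by adjunction.

Now let the degrees tend to infinity. Suppose that $K_Y\cdot\om>2\varepsilon H\cdot\om$, with $H$ ample on a model $Y$ and $\varepsilon>0$. Let $\xi$ be the tautological class of $\PP(\Omega_Y)$, and choose $b>0$ with $\xi+bH$ nef. For a higher model $Y'$, put $F=\xi+bH+A\om_{Y'}$ on $\PP(\Omega_Y)\times_YY'$. Then
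$$F^3-3(b+\varepsilon)F^2\cdot H\geq3A(K_Y\cdot\om-2\varepsilon H\cdot\om)-c,$$
with $c$ independent of $A$ and $Y'$. Fix $A$ making this positive. Then $\xi+A\om_{Y'}-\varepsilon H$ is big. Since $\xi\cdot\Gamma'_\ell\leq0$, we get $A\om_{Y'}^2\geq\varepsilon H\cdot\om$ for all $Y'$. This contradicts $\om^2=0$.
\end{proof}

\section{The DML property}\label{dml}
\subsection{The chain of curves}
Suppose that Theorem A or B fails. If the closure of the orbit has dimension at most one, its one-dimensional components are periodic and the conclusion holds. So it has dimension two. Pass to an iterate, to a component of this closure, and to its normalization. We may then assume that $U$ is a normal irreducible surface and that the orbit $x_n=f^n(x)$ is dense. Moreover some irreducible curve $C$ contains infinitely many $x_n$. We call such a curve a \emph{return curve}, and we seek a contradiction.

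Choose a normal projective $\overline U\supset U$, embedded in some $\PP^N$, and a birational morphism $X\to\overline U$ with $X$ smooth and projective. For Theorem B we replace $\overline U$ by $X$. After dropping finitely many terms, $(x_n)$ is an orbit in $X$ that avoids $I(f)$ and the curves contracted by $f$.

\begin{lem}\label{gaps}
The gaps between successive visits of a dense orbit to an irreducible curve tend to infinity. Hence its visits to a proper closed subset have Banach density zero.
\end{lem}
\begin{proof}
If a gap $g$ occurs infinitely often, the curve is fixed by $f^g$ and the orbit is not dense.
\end{proof}

Let $\sN=\{n\mid x_n\in C\}$, and fix a nonprincipal ultrafilter $\fU$ containing $\sN$. For each $m\in\Z$ there is a unique irreducible curve $C_m\subset X$ that contains $x_{n+m}$ for $\fU$-almost all $n$. We have $f(C_m)=C_{m+1}$. These curves are distinct, defined over $K$, and of genus at most one. Let $\widetilde C_m$ be the normalization of $C_m$, and put
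$$\delta_m=L\cdot C_m,\qquad d_m=\deg(C_m\to C_{m+1})\leq\la_2 .$$
Define $a_m$ by $a_0=\delta_0$ and $a_{m+1}/a_m=d_m\delta_{m+1}/\delta_m$. For $j\geq0$,
\begin{equation}\label{ratio}
\frac{a_{m+j}}{a_m}=\frac{L_j\cdot C_m}{\delta_m}=\lim_{n\to\infty,\ x_n\in C_m}\frac{h(x_{n+j})}{h(x_n)}.
\end{equation}
For $m\leq0$, the degree of $C_m\to C$ is $\delta_m/a_m$. If $\om$ is nef and $f^*\om=\nu\om$, then Lemma \ref{proj}(a) gives, for all $m\in\Z$,
\begin{equation}\label{eigen}
\nu^m\pair\om C=a_m\pair\om{C_m}/\delta_m\leq c\,a_m .
\end{equation}

\subsection{The $p$-adic argument}
\begin{lem}[\cite{BGT,Poo}]\label{etale}
Let $V$ be a smooth open subset on which $f$ is defined and \'etale, all extended over $R$. There is no maximal ideal $\fm$ of $R$ such that $x_n\in V(R_\fm)$ for all large $n$.
\end{lem}
\begin{proof}
Suppose there is. A generic lift of the point $\fm$ embeds $R_\fm$ locally in the integers of a $p$-adic field. Some iterate of $f$ maps the residue polydisc of some $x_n$ to itself, with invertible differential. By \cite{BGT,Poo}, the orbit is then a $p$-adic analytic function of $n$ on each of finitely many arithmetic progressions covering the large integers. So $\sN$ contains an infinite progression, against Lemma \ref{gaps}.
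\end{proof}

In the rest of this section $f$ is an endomorphism of $U$. Then all $x_n$ lie in $U(R)$, and Siegel's theorem shows that
\begin{equation}\label{siegel}
\text{each $\widetilde C_m$ has at most two points not lying over $U$.}
\end{equation}
Let $\Cr$ be the closed set of $p\in U$ such that $p$ or $f(p)$ is singular, or $f$ is not \'etale at $p$. Let $\sW_U$ be the set of irreducible curves of $U$ which have a dense forward orbit and along which some iterate of $f$ is not \'etale.

\begin{pro}\label{infinite}
The set $\sW_U$ is infinite.
\end{pro}
\begin{proof}
Suppose it is finite, and let $E\in\sW_U$. By Lemma \ref{gaps} there is $l$ such that $f^l(E')\not\subset E$ for all $E'\in\sW_U$. As $U$ is normal, $f^{-l}(E)$ has no isolated points, by going-down. Its components do not have dense orbits, since otherwise they would belong to $\sW_U$.

If $p$ is an isolated point of $\Cr$, then $f(p)$ is singular by purity of the branch locus, so $f(p)\in\Cr$. Hence $p$ is preperiodic, or some iterate of $p$ lies on a curve of $\Cr$.

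So there is a proper closed set $P$ with $f(P)\subset P$ and the following properties. Each curve $E\subset\Cr$ satisfies $f^{-l}(E)\subset P$ for some $l\geq0$. Each isolated point of $\Cr$ lies in $P$ or is eventually mapped into such a curve. These inclusions persist modulo every $\fm$. Therefore a periodic cycle modulo $\fm$ which avoids $P$ also avoids $\Cr$.

Pick three points of the orbit in $C\setminus P$, and enlarge $R$ so that they avoid $P$ modulo every $\fm$. By Siegel's theorem, some later $x_n\in C$ is congruent to one of them modulo some $\fm$. That point is periodic modulo $\fm$, and its cycle avoids $P$. This contradicts Lemma \ref{etale}.
\end{proof}

\section{A criterion for positivity}\label{positivity}
Let $\Sigma$ be the finite set of curves of $X$ of the form $f(F)$, where the prime divisor $F$ is exceptional over $X$ or has $e_F(f)>1$.

\begin{pro}\label{key}
Assume $\la_2\geq\la_1>1$. Let $\om$ be a normalized nef class with $\om^2=0$, $\kappa(\om)\leq0$ and $f^*\om=\nu\om$. Suppose that $\nu>1$, or that $\nu=1$ and $\sum_{m\leq0}a_m<\infty$. Then $\pair\om C>0$.
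\end{pro}
\begin{proof}
Suppose $\pair\om C=0$. By Lemma \ref{proj}(a), the same holds for every curve in the grand orbit of $C$. Let $B\subset X$ be a proper closed set outside which $f$ is defined and \'etale. As $C$ is not preperiodic, the forward orbit of a given curve contains $C_m$ for only finitely many $m<0$. Replacing $C$ by some $C_m$, we may thus assume that neither $C$ nor any of its iterated preimages belongs to $\Sigma$ or lies in $B$.

Write $m_p=m_p(\om)$. We have $f_*\om=\mu\om$ with $\mu=\la_2/\nu$.
\smallskip

\emph{Step 1: $m_{x_j}=0$ for some $j$.} If $f$ is defined at $p$, then $f^*\mathbf e_{f(p)}-\mathbf e_p$ is effective, so $\mu m_{f(p)}\geq m_p$. If $p\notin B$, then $f_*\mathbf e_p=\mathbf e_{f(p)}$, so $m_{f(p)}=\nu m_p$. When $\nu>1$, Lemma \ref{gaps} shows that $m_{x_0}>0$ would force $m_{x_j}\to\infty$, which is absurd.

Let $\nu=1$ and $j\in\sN$. For $m<0$, let $S_m\subset\widetilde C_m$ be the set of points above $x_j$ whose images in $C_m,\dots,C_{-1}$ avoid $B$. The Riemann--Hurwitz formula and B\'ezout's theorem give $\#S_m\geq d_m\#S_{m+1}-c\delta_m$. So $s_m=a_m\#S_m/\delta_m$ satisfies $s_m\geq s_{m+1}-ca_m$. Choose $m_0$ with $c\sum_{m<m_0}a_m<1/2$, and then $j$ with $s_{m_0}=1$. A point of $C_m$ has at most $\delta_m$ branches, so the image of $S_m$ in $X$ has at least $1/(2a_m)$ points for $m<m_0$. They all have multiplicity $m_{x_j}$, and $a_m\to0$. Hence $m_{x_j}=0$.
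\smallskip

\emph{Step 2: a divisor of large arithmetic genus.} For each $n\in\sN$ with $n>j$, some irreducible curve through $x_j$ is mapped onto $C$ by $f^{n-j}$. These curves are distinct. Let $G$ be the sum of four of them. Let $Y$ be obtained by blowing up finitely many points with $m_p>0$. Then $\om\cdot G_Y$ can be made arbitrarily small. The four components still meet at $x_j$, so
$$G_Y\cdot(G_Y+K_Y)\geq4\cdot(-2)+2\cdot6=4 .$$
Take a model $Y'$ on which $f^n$ is a morphism to $Y$, and put $W=f^{n*}G_Y$. The branch divisor of $Y'\to Y$ contains no component of $G_Y$. Hence
\begin{equation}\label{big}
W\cdot(W+K_{Y'})\geq4\la_2^n .
\end{equation}
Moreover $W\cdot\om=\mu^nG_Y\cdot\om$. The number $t=L\cdot W$ satisfies $0\leq t\leq c\deg f^n\leq c'\la_2^n$, with constants independent of $Y$. For $\la_2=\la_1$ this uses Theorem \ref{bfj}.
\smallskip

\emph{Step 3: integrality.} Write $W-t\om=w-\sum\varepsilon_p\mathbf e_p$, where $w\in N^1(X)_{\mathbb R}$ is orthogonal to $L$. Expanding, we find
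$$W\cdot(W+K_{Y'})=2t\,W\cdot\om+t\kappa(\om)+(w^2+K_X\cdot w)+\sum_p(\varepsilon_p-\varepsilon_p^2).$$
The third term is bounded above, by the Hodge index theorem. Since $\varepsilon_p+tm_p\in\Z$, we have $\varepsilon_p-\varepsilon_p^2\leq\min(1,tm_p)$. Let $Y$ grow with $n$ fixed. Then \eqref{big} yields
$$4\leq c\la_2^{-n}+\sum_p\min(\la_2^{-n},c'm_p).$$
As $\sum m_p<\infty$, the right side tends to $0$ when $n\to\infty$, a contradiction.
\end{proof}

\section{The case $\la_1=1$}\label{zero}
Here we prove Theorem A when $\la_1=1$. Then $f$ is birational. By \cite[Theorem 0.2]{DF}, either an iterate of $f$ is birationally conjugate to an automorphism of a projective surface $X'$, or $f$ preserves a ruling.

In the first case, choose $X$ dominating $X'$. The image of the orbit in $X'$ is a finite union of orbits of the automorphism. The theorem of \cite{BGT} then contradicts Lemma \ref{gaps}.

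In the second case, choose $X$ so that the ruling is a morphism $\pi$. The curves $C_m$ are horizontal, because the $\pi(x_n)$ are distinct. As $f$ is birational, each $E\in\sW_U$ is contracted by some iterate to a point of $U$ with dense orbit.

Now $f$ permutes the horizontal curves of $X$, and only finitely many of them are contracted in $\overline U$. If one is contracted to $p\in U$, its image is contracted to $f(p)$, so $p$ is preperiodic. Thus all members of $\sW_U$ are vertical. By Proposition \ref{infinite}, three of them are smooth fibres $E_1,E_2,E_3$ of $\pi$.

For $m\ll0$ each $f^{-m}(E_i)$ is a point. By Lemma \ref{gaps}, we can choose $m$ such that none of these three points lies on $C$. Then $C_m$ meets each $E_i$, but not over $U$. This contradicts \eqref{siegel}.

\section{Lower bound on heights when $\la_1>1$}\label{heights}
\begin{proof}[Proof of Theorem \ref{growth}]
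Write $h_n=h(x_n)$, which tends to infinity. The class $L_1$ is big and no return curve is contracted, so $h_{n+1}/h_n$ lies between two positive constants.

We shall find $q\geq1$, $\tau\geq\rho^q$ and a proper closed set $B$ with the following properties. Call $n$ \emph{good} if $h_{n+q}\geq\tau h_n$.
\begin{enumerate}
\item If $n$ is large and good, and $x_n\notin B$, then $n+q$ is good.
\item For each return curve $\Gamma$ there is $m\geq1$ such that $n+m$ is good for all large $n$ with $x_n\in\Gamma$.
\end{enumerate}
Granting this, start from a large good index given by (2) for $C$. Applying (1), or (2) for the components of $B$, we get an increasing sequence of good indices with bounded steps. Each step has length $q$ and multiplies the height by at least $\tau$, unless it starts in $B$. By Lemma \ref{gaps}, $h_{n+j}\geq\rho^{j-o(j)}h_n$ uniformly in $n$. As $\rho<\la_1$ is arbitrary, the theorem follows.

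Suppose $\la_2=\la_1^2$. For large $q$, Siu's criterion shows that $L_q-\rho^qL$ is big. With $\tau=\rho^q$, every large $n$ such that $x_n$ lies outside some proper closed set is good. This gives (1) and (2).

Suppose $\la_2<\la_1^2$. By Theorem \ref{bfj} there is $b>0$ with
\begin{equation}\label{spectral}
L_n\cdot\om=b\la_1^n(\theta\cdot\om)+O(\la_2^{n/2}),
\end{equation}
uniformly for normalized nef $\om$. By duality, $L_{2q}-\la_1^qL_q+c\la_1^q\la_2^{q/2}L$ is big, with $c$ independent of $q$. So for large $n$ with $x_n$ outside some $B$,
$$h_{n+2q}\geq\la_1^qh_{n+q}-c\la_1^q\la_2^{q/2}h_n .$$
This gives (1) for $q$ large and $\tau=\la_1^q/2$.

Assume that (2) fails for a return curve, which we may call $C$. By \eqref{ratio}, $a_{m+q}\leq\tau a_m$ for all $m\geq1$. Then $\pair\theta C=0$ by \eqref{eigen}. Every limit $\om$ of $C_m/\delta_m$ as $m\to+\infty$ satisfies $L_{iq}\cdot\om\leq\tau^i$ for all $i$. So $\theta\cdot\om=0$ by \eqref{spectral}, and therefore $C_m/\delta_m\to\theta$ and $\theta^2=0$.

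If $\la_2\geq\la_1$, Lemma \ref{isotropic} and Proposition \ref{key} give $\pair\theta C>0$, a contradiction. If $\la_2<\la_1$, then $a_{m+1}/a_m\to L\cdot f_*\theta=\la_2/\la_1<1$. This is impossible, since $a_m\geq1$ for $m\geq0$.
\end{proof}

By \eqref{ratio}, for every $1<\rho<\la_1$ we now have
\begin{equation}\label{fast}
a_{m+j}\geq c\rho^ja_m\qquad(m\in\Z,\ j\geq0).
\end{equation}

\begin{proof}[Proof of Theorem B(i)]
By \eqref{fast}, $d_{-1}\cdots d_{-j}=\delta_{-j}/a_{-j}\geq c\rho^j$ for every $\rho<\la_1$. As $d_m\leq\la_2\leq\la_1$, we must have $\la_2=\la_1$, and $d_m=\la_2$ for infinitely many $m<0$.

Let $\om$ be a limit of $C_m/\delta_m$ as $m\to-\infty$. For each $j$ we have $\om=sf^j_*\om'$, with $\om'$ normalized nef and $s\leq c\rho^{-j}$. Take $\rho>\sqrt{\la_2}$. Theorem \ref{bfj} shows that $\alpha\cdot\om=0$ whenever $\alpha\cdot\theta_*=0$. Hence $C_m/\delta_m\to\theta_*$.

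When $d_m=\la_2$ we have $f^*C_{m+1}=C_m$ as classes. So $f^*\theta_*$ is proportional to $\theta_*$, and $f_*f^*=\la_2$ forces $f^*\theta_*=\theta_*$. Thus $\theta_*^2=0$, and $\kappa(\theta_*)\leq0$ by Lemma \ref{isotropic}. By \eqref{fast} we have $\sum_{m\leq0}a_m<\infty$, so \eqref{eigen} gives $\pair{\theta_*}C=0$. This contradicts Proposition \ref{key}.
\end{proof}

\section{Bounds on degrees when $\la_2>\la_1$}\label{degrees}
From now on $\la_2>\la_1$, and so $\la_1>1$. We study the condition
\begin{equation}\label{exp}
\limsup_{m\to-\infty}\frac{\log\delta_m}{|m|}>0 .
\end{equation}

\subsection{A lower bound from congruences}
\begin{lem}\label{equations}
For $m\leq0$, the image of $C_m$ in $\overline U\subset\PP^N$ is cut out by forms over $K$ of degree $O(\delta_m)$ and height $O(\delta_m^3)$. In particular, $\delta_m\to\infty$ as $m\to-\infty$.
\end{lem}
\begin{proof}
By Siu's criterion, $L_q-2L$ is big for some $q$. So $h(y)\leq h(f^q(y))/2+c$ outside a proper closed set. Every curve has infinitely many $k$-points of bounded height. By descending induction on $m$, one bound works for all $C_m$ with $m\leq0$.

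An irreducible curve of degree $\delta$ is cut out set-theoretically by the forms of degree $\delta$ vanishing on it. These are the forms vanishing at any $\delta^2+1$ given points of the curve. We choose points of bounded height. The reduced echelon basis of this space of forms is defined over $K$, and has height $O(\delta^3)$ by Cramer's rule. The last assertion follows from the Northcott property.
\end{proof}

\begin{pro}\label{congruence}
Let $n_0\in\sN$ and $c>0$. Suppose that for infinitely many $n\in\sN$ there are integers $i_v\geq0$ with $\sum w_vi_v\geq c\,h(x_n)$ and
$$x_{j+n-n_0}\equiv x_j\bmod v^{i_v}\qquad\text{for all $v$ and all $j\geq n_0$.}$$
Then \eqref{exp} holds.
\end{pro}
\begin{proof}
Suppose $\delta_m=e^{o(|m|)}$. Take such an $n$, large, and put $r=n-n_0$. Choose $m\in[-2r,-r)$ such that $n'+m\equiv n_0\bmod r$ for $\fU$-almost all $n'$. For almost all $n'$, the point $x_{n'+m}$ lies on $C_m$ and is congruent to $x_{n_0}$ modulo every $v^{i_v}$.

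If $x_{n_0}\notin C_m$, then \eqref{liouville} and Lemma \ref{equations} give $h(x_n)=e^{o(n)}$. If $x_{n_0}\in C_m$, then $x_n\in C_{m+r}\cap C$ with $m+r<0$. So $x_n$ is a zero of a form of degree and height $e^{o(n)}$ which does not vanish on the fixed curve $C$. Elimination gives $h(x_n)=e^{o(n)}$ again. Both cases contradict Theorem \ref{growth}.
\end{proof}

\subsection{Wandering critical curves}
Let $\sW$ be the set of irreducible curves of $X$ which some iterate $f^i$, $i\geq0$, maps onto a curve $E\subset X$ of one of the following kinds:
\begin{enumerate}
\item[(W1)] $e_E(f)>1$, and the $f^j(E)$ are pairwise distinct curves of $X$;
\item[(W2)] $f$ is an endomorphism of $U$, and $E$ is a curve of $U$ which some iterate contracts to a point with dense orbit.
\end{enumerate}
For endomorphisms we have $\sW_U\subset\sW$.

\begin{pro}\label{main}
Assume that \eqref{exp} holds and that $\sW$ is infinite. Then $\la_2=\la_1^2$, and some limit $\om$ of $C_m/\delta_m$ as $m\to-\infty$ satisfies
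$$\om^2=0,\qquad f^*\om=\la_1\om,\qquad\pair\om C>0,\qquad\pair\om E=0\ \text{ for all }E\in\sW.$$
\end{pro}
\begin{proof}
The sequences $\sigma_m=(C_{m+i}/\delta_{m+i},\,d_{m+i})_{i\in\Z}$ form an orbit of the shift, with compact metrizable closure. On this closure the function $\chi((\om_i,\bar d_i)_i)=\log(\bar d_0/(L_1\cdot\om_0))$ is continuous, and $\chi(\sigma_m)=\log(\delta_m/\delta_{m+1})$. Average over $\sigma_m,\dots,\sigma_{-1}$, pass to a limit, and take an ergodic component. By \eqref{exp} we get an ergodic probability measure with $\int\chi>0$, carried by the limit points of $\sigma_m$ as $m\to-\infty$.

For such a point $\sigma=(\om_i,\bar d_i)_i$, the $\om_i$ are normalized nef classes. We have $f^j_*\om_0=A_j\om_j$, where $A_j=L_j\cdot\om_0\geq c\rho^j$ by \eqref{fast}. Birkhoff's theorem gives, almost surely,
\begin{equation}\label{sheets}
\bar d_0\cdots\bar d_{j-1}/\deg f^j\to\infty .
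\end{equation}

\emph{Step 1: $\kappa(\om_0)\leq0$ almost surely.} We have $A_j(\theta\cdot\om_j)=\la_1^j(\theta\cdot\om_0)$, so the event $\theta\cdot\om_0=0$ is invariant. If it has full measure, then $\om_0^2=0$ and Lemma \ref{isotropic} applies.

Otherwise $\theta\cdot\om_0>0$ almost surely. Choose $\varepsilon>0$ such that $\theta\cdot\om_0>\varepsilon$ with probability greater than $1/2$. For each $j$, some $\sigma$ has both $\theta\cdot\om_0>\varepsilon$ and $\theta\cdot\om_j>\varepsilon$, and hence $A_j\leq c\la_1^j$. Also $L_j\cdot\theta=(\la_2/\la_1)^j\leq\la_1^j$. So \eqref{rkt} with $\alpha=\theta+\om_0$ gives $\deg f^j=O(\la_1^j)$.

Fix a model $Y$. The map $f^j:X\dashrightarrow Y$ is given by a linear system of degree $O(\la_1^j)$. It therefore becomes a morphism on a model $X_j$ obtained by $O(\la_1^{2j})$ blowups. As $\sum m_p(\om_0)^2<\infty$, a sum of $r$ of these multiplicities is $o(\sqrt r)$. So for each fixed $\sigma$,
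$$A_j(K_Y\cdot\om_j)=f^{j*}K_Y\cdot\om_0\leq K_{X_j}\cdot\om_0=o(\la_1^j).$$
Thus $\limsup_j(K_Y\cdot\om_j)/(\theta\cdot\om_j)\leq0$. By recurrence, $K_Y\cdot\om_0\leq0$ almost surely. There are only countably many $Y$.
\smallskip

\emph{Step 2: $\pair{\om_0}E=0$ almost surely for $E$ of kind (W2).} Let $f^s(E)=p$. If the claim fails, recurrence gives $\sigma$ and $g\geq1$ with $\pair{\om_0}E>0$ and $\pair{\om_g}E>0$. Take a model on which $f^s$ is a morphism to $\overline U$. There, both $C_m$ and $C_{m+g}$ meet $E$ for infinitely many $m<0$. So $f^{-m-s}(p)$ and $f^{-m-s-g}(p)$ lie on $C$, against Lemma \ref{gaps}.
\smallskip

\emph{Step 3: the same holds for $E$ of kind (W1).} By Lemma \ref{proj}(b),
\begin{equation}\label{push}
\pair{\om_0}E\leq A_i\pair{\om_i}{f^i(E)} .
\end{equation}
So we may assume that $E$ is the last ramified curve in its forward orbit.

For each curve of $\Sigma$ whose forward orbit meets that of $E$, choose a meeting point $f^b(E)$. Let $s\geq1$ exceed all these $b$, and put $G=f^s(E)$. As the $f^j(E)$ are distinct, any chain of prime divisors from a curve of $\Sigma$ to $f^j(G)$ passes through $G$. Hence, for a prime divisor $F$,
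\begin{equation}\label{unram}
f^{l+j}(F)=f^j(G)\ \text{ and }\ f^l(F)\neq G\quad\Longrightarrow\quad e_F(f^{l+j})=1 .
\end{equation}
Moreover $e_G(f^j)=1$, and $n_j:=\deg(G\to f^j(G))\leq c\deg f^j$.

Suppose the claim fails. Fix $\sigma=\lim\sigma_{m_\ell}$ which satisfies \eqref{sheets} and Step 1, and for which $\pair{\om_i}E$ does not tend to $0$ as $i\to+\infty$. Then $A_i\pair{\om_i}E$ is unbounded. Given $i\geq0$, use \eqref{sheets} to choose $j$ such that, with $n=i+s+j$,
\begin{equation}\label{many}
\bar d_{i+s}\cdots\bar d_{n-1}>2n_j .
\end{equation}

Let $\Gamma_\ell$ be the Galois closure of $\widetilde C_{m_\ell}\to\widetilde C_{m_\ell+n}$. This cover has degree $D=\bar d_0\cdots\bar d_{n-1}$ and at most $2D$ branch points. So $\Gamma_\ell$ has bounded genus. Its $D$ maps to $C_{m_\ell}$ send it birationally into the $D$-fold fibre product of $f^n$. After extraction, all $\Gamma_\ell$ lie in one component dominating $X$. Let $Y$ be a smooth projective model of it, with projections $y_1,\dots,y_D:Y\to X$. After a further extraction, $\Gamma_\ell/(y_1^*L\cdot\Gamma_\ell)$ tends to a nef class $\widetilde\om$ on $Y$, and $y_{a*}\widetilde\om=\om_0$ for all $a$. The degrees of the $\Gamma_\ell$ tend to infinity by Lemma \ref{equations}.

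Give each prime divisor $F$ over $Y$ with $f^iy_1(F)=E$ the mass $e_F(f^iy_1)\pair{\widetilde\om}F$. By Lemma \ref{proj}(b), the total mass is $A_i\pair{\om_i}E$. Among the maps $f^{i+s}y_a$ there are exactly $\bar d_{i+s}\cdots\bar d_{n-1}$ distinct ones, each repeated equally often. They all have the same composite with $f^j$. Since $f^j$ is \'etale along $G$, those that send $F$ to $G$ are determined by their restrictions to $F$, so there are at most $n_j$ of them. By \eqref{many}, there is an index $a$ such that the divisors $F$ with $f^{i+s}y_a(F)\neq G$ carry at least half of the mass. For these $F$, \eqref{unram} gives
$$e_F(y_a)=e_F(f^ny_a)=e_F(f^ny_1)\geq2e_F(f^iy_1),$$
and therefore $e_F(y_a)-e_F(y_1)\geq e_F(f^iy_1)$.

Take functions $u,v$ on $X$ with poles bounded by $L$ and with $\eta=du\wedge dv\neq0$. For $y=y_1$ or $y_a$ we have
$$\operatorname{ord}_F(y^*\eta)=e_F(y)(1+\operatorname{ord}_{y(F)}\eta)-1 .$$
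On a model $X'$, the divisor of $\eta$ is the pull-back of $\operatorname{div}_X\eta$ plus $K_{X'/X}$. So Step 1 shows that $c_0=\sum_{F'}|\operatorname{ord}_{F'}\eta|\,\pair{\om_0}{F'}$ is finite, the sum being over all prime divisors over $X$.

For a map $\phi$ from $Y$ to a projective space, write $H(\phi)=\widetilde\om\cdot\phi^*\sO(1)$. Count the zeros of $J=y_a^*\eta/y_1^*\eta$ along the divisors $F$ above, and bound the terms involving $\eta$ by Lemma \ref{proj}(b). We obtain
$$H(J)\geq\tfrac12A_i\pair{\om_i}E-2c_0 .$$
Now $J$ is the determinant of $y_a^*du,y_a^*dv$ in the basis $\alpha_1=y_1^*du$, $\alpha_2=y_1^*dv$. So one of these two forms, say $\phi_1\alpha_1+\phi_2\alpha_2$, has $H(1:\phi_1:\phi_2)\geq H(J)/2$. By the choice of $i$, this can be made as large as we like.

Do this once to get a form $\alpha_3$ with $H_3>36$, in the notation of Theorem \ref{forms} and with degrees normalized by $y_1^*L$. Do it again, with a larger $n$ and along a subsequence. The new surface dominates the old one compatibly with $y_1$, and we get a form $\alpha_4$ with $H_4\geq3H_3$. The poles of the four forms are bounded by twice a sum of three divisors $y_a^*L$, so we may take $\mu=6$. This contradicts Theorem \ref{forms}.
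\smallskip

\emph{Step 4: conclusion.} By Steps 2 and 3 and \eqref{push}, almost surely $\pair{\om_0}E=0$ for all $E\in\sW$. Let $\om$ be a normalized limit of distinct members of $\sW$. Step 1 and Lemma \ref{proj}(c) give $\om_0\cdot\om=0$. So almost surely all $\om_i$ equal $\om$, and $\om^2=0$.

Thus $f_*\om=A_1\om$. Since $c\rho^j\leq A_1^j\leq c'\deg f^j$ for every $\rho<\la_1$, we have $A_1=\la_1$. As $f^*\om\cdot\om=0$, it follows that $f^*\om=\nu\om$ with $\nu=\la_2/\la_1\in(1,\la_1]$. Proposition \ref{key} gives $\pair\om C>0$. Finally, \eqref{eigen} and \eqref{fast} with $m\to-\infty$ give $\nu\geq\la_1$.
\end{proof}

\section{Proof of Theorems A and B}\label{final}
\begin{proof}[Proof of Theorem A]
By Section \ref{zero} and Theorem B(i), we may assume $\la_2>\la_1$. Since $f$ is a morphism over $R$, a congruence between $x_{n_0}$ and $x_n$ propagates along the orbit. So Lemma \ref{roth} and Proposition \ref{congruence} give \eqref{exp}. By Proposition \ref{infinite}, Proposition \ref{main} applies. Let $\om=\lim C_{m_\ell}/\delta_{m_\ell}$ be the class it provides. We show that $\om$ comes from an invariant fibration.
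\smallskip

\emph{Step 1: $\om$ has no base points in $U$, after shrinking $U$.} For $q\in\overline U$, let $\mathcal H_q\subset\mathrm L^2$ be the closed span of the Cartier classes of the curves, on all models, that are contracted to $q$. These spaces are negative definite and mutually orthogonal. Let $-Z_q$ be the projection of $\om$ to $\mathcal H_q$, and put $s_q=-Z_q^2$. Then $\sum s_q<\infty$. If $s_q>0$, then $q\in C_{m_\ell}$ for large $\ell$. In that case $Z_q$ has a positive coefficient along every prime divisor over $q$, by the negativity lemma.

Let $p\in U$ and $q=f(p)$. Then $f_*\mathcal H_p\subset\mathcal H_q$. For $H$ ample on $\overline U$, both $Z_p$ and $f^*Z_q$ lie in the negative definite space $(f^*H)^\perp$. As $\la_2=\la_1^2$, the Cauchy--Schwarz inequality gives
$$\la_1s_p=f^*\om\cdot Z_p=\om\cdot f_*Z_p=-f^*Z_q\cdot Z_p\leq\la_1\sqrt{s_ps_q}.$$
So $s_p\leq s_q$. If $s_p=s_q>0$, then $f^*Z_q=\la_1Z_p$. The curves of a model that $f$ contracts to $q$ are numerically independent, so comparing supports shows that $p$ is the only preimage of $q$ in $U$.

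It follows that any $p\in U$ with $s_p>0$ is preperiodic, and in fact lies in a totally invariant cycle. Removing such cycles from $U$ preserves our hypotheses. By \eqref{siegel} there are at most two such points, and we remove them.
\smallskip

\emph{Step 2: $\om$ is Cartier.} Each point $p$ with $m_p(\om)>0$ now lies over $\overline U\setminus U$, and lies on $C_{m_\ell}$ for large $\ell$. By \eqref{siegel}, these points form at most two chains of infinitely near points. Suppose there are infinitely many. Exhaust them by models $Y_l$, where $Y_l$ is obtained by blowing up $l$ of them.

Then $\om_{Y_l}^2>0$, so the curves of $Y_l$ orthogonal to $\om_{Y_l}$ are numerically independent. There are thus at most $l+\dim N^1(X)_{\mathbb R}$ of them. They include at least $l-4$ exceptional curves, since two branches meet at most four of these. All but at most two members of $\sW$ contain only finitely many points of the chains, and each of them is orthogonal to $\om_{Y_l}$ for large $l$. As $\sW$ is infinite, this is a contradiction.
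\smallskip

\emph{Step 3: the fibration.} Let $\om$ be pulled back from the model $Y$. The members of $\sW$ with negative self-intersection on $Y$ give nonzero vectors of the definite space $\om^\perp/\mathbb R\om$ with pairwise nonacute angles. So there are finitely many of them. The other members are proportional to $\om$, and hence pairwise disjoint. We obtain a fibration $\pi:Y\to B$ whose fibres are proportional to $\om$, and all members of $\sW$ are vertical.

By Step 1, $\pi$ induces a morphism $U\to B$. Since $f^*\om=\la_1\om$, we have $\pi\circ f=g\circ\pi$ for an endomorphism $g$ of $B$ of degree $\la_1\geq2$.

We finish by choosing a prime on the base, in the spirit of \cite{GX}. Let $P\subset U$ be a proper closed set with $f(P)\subset P$, containing the components of $\Cr$ whose orbits are not dense. The other components of $\Cr$ are vertical. Let $T\subset B$ be a finite set containing their images and $\pi(C\cap P)$. Let $O\subset B\setminus T$ be a finite union of cycles of $g$ with at least three points. Enlarge $K$ and $R$ so that $O$ and $T$ are disjoint modulo every $\fm$.

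By Siegel's theorem, some $\pi(x_j)$ lies in $O$ modulo some $\fm$. From then on the reduced orbit stays above $O$. It cannot enter $P$, for it would then meet $C\cap P$ at all large times in $\sN$. So it avoids $\Cr$, which contradicts Lemma \ref{etale}.
\end{proof}

\begin{proof}[Proof of Theorem B(ii)]
Here $K$ is a number field, and we may assume $\la_2>\la_1$. If $f$ is ramified along some return curve, we choose $C$ to be this curve and put $Z=I(f)$. Otherwise, let $Z$ be the set where $f$ is undefined or not \'etale. In both cases the orbit avoids $Z$ after finitely many terms are dropped.

The $abc$ conjecture implies Vojta's truncated inequality for curves \cite{vF}. For distinct $P_1,P_2,P_3\in\widetilde C_0(K)$ we have $\deg(K_{\widetilde C_0}+\sum P_i)\geq1$. So for $n\in\sN$, the primes modulo which $x_n$ is congruent to some $P_i$ have total weight at least $c_1h(x_n)-O(1)$. The constant $c_1>0$ does not depend on the $P_i$.

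We discard the bad primes, much as in \cite{GNT}. The primes modulo which $x_j$ lies in $Z$ have total weight at most $c\,h(x_j)$. By Theorem \ref{growth}, there is $M$ such that these weights, summed over $j<n-M$, are at most $c_1h(x_n)/2$ for all $n$.

Let $\Phi\subset\widetilde C_0$ be the finite set of images of the points of $\widetilde C_0,\dots,\widetilde C_{-M}$ lying over $Z$. Choose $P_i=x_{n_i}$ to be smooth points of $C$ outside $\Phi$. For $\fU$-almost all $n$ we have $x_{n-l}\in C_{-l}$ for $0\leq l\leq M$. Outside a fixed finite set of primes, a congruence $x_n\equiv P_i$ therefore prevents $x_{n-M},\dots,x_n$ from reducing into $Z$.

So one of the $n_i$, which we call $n_0$, has the following property for infinitely many $n\in\sN$. There are primes of total weight at least $c_1h(x_n)/7$ modulo which $x_n\equiv x_{n_0}$ and $x_{n_0},\dots,x_n$ avoid $Z$. Modulo these primes, the orbit of $x_{n_0}$ has period dividing $n-n_0$ and never meets $Z$.

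If $Z$ contains the critical locus, this contradicts Lemma \ref{etale}. Otherwise $f$ is ramified along $C$, so $\sW$ contains $C_m$ for all $m\leq0$. Proposition \ref{congruence} gives \eqref{exp}. Then Proposition \ref{main} gives both $\pair\om C>0$ and $\pair\om C=0$, a contradiction.
\end{proof}

\end{document}
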